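# The homotopy type of a semi-algebraic set in singly exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a semi-algebraic set $S\subset\mathbb R^k$ defined by integer polynomials, we compute a simplicial complex homotopy equivalent to $S$ in time singly exponential in $k$. The algorithm is deterministic and assumes no smoothness, compactness or conditioning. Hence all integral homology groups of $S$ are computable in singly exponential time. We also show that computing the Betti numbers is FPSPACE-complete. The main step re-embeds a cube so that it has bounded geometry and singly exponential size, and so that the defining polynomials vary slowly near their zeros.

## 1. Introduction

Let $S\subset\mathbb R^k$, $k\ge2$, be defined by a Boolean formula with $s$ atoms $f>0$, $f=0$ or $f<0$. The polynomials have degree at most $d$ and integer coefficients of bit size at most $\tau$. Put $N=\max(2,s,d,\tau)$.

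The Betti numbers of $S$ are at most singly exponential in $k$ (Oleinik–Petrovskii, Thom, Milnor; see [GV] for general formulas). Whether they can be *computed* in singly exponential time is a central open problem of algorithmic real algebraic geometry [Ba2, BK]. The best previous results are as follows.

* **All Betti numbers.** Triangulation by cylindrical algebraic decomposition takes $(sd)^{2^{O(k)}}$ arithmetic operations [BPR1]. This was the best general worst-case bound.
* **The first few Betti numbers.** Singly exponential algorithms are known for $b_0$ [Ca, GrV] and $b_1$ [BPR2]. Basu [Ba1] computes $b_0,\dots,b_\ell$ in $(sd)^{k^{O(\ell)}}$ operations. Within the same bound, Basu and Karisani [BK] compute a complex that is $\ell$-equivalent to $S$. They ask for a homotopy equivalent complex in singly exponential time.
* **Special classes.** Basu, Pasechnik and Roy [BPaR] allow $m$ further polynomials that depend quadratically on $\ell$ further variables, with complexity $(\ell smd)^{2^{O(m+k)}}$. Scheiblechner [Sc] treats smooth complex projective varieties in singly exponential time.
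* **Well-conditioned inputs.** The numerical algorithms of [BCL, BCT] are singly exponential outside a set of inputs of exponentially small measure. Their cost involves a power of a condition number, which can be doubly exponential or infinite.
* **Hardness.** Bürgisser and Cucker [BC] proved that computing $b_i$ is FPSPACE-hard for each $i$. They left membership in FPSPACE open for $i\geq1$.

**Theorem 1.** *A deterministic algorithm lists, in time $N^{k^{O(1)}}$, all simplices of a simplicial complex of dimension at most $k+1$ that is homotopy equivalent to $S$. Such a complex, of size $N^{k^{O(1)}}$, can also be computed in work space $(k\log N)^{O(1)}$.*

**Corollary 2.**

1. *All groups $H_i(S;\mathbb Z)$ can be computed in time $N^{k^{O(1)}}$.*
2. *All Betti numbers of $S$ can be computed in polynomial space. The problem is therefore FPSPACE-complete.*
3. *The torsion subgroup of $H_*(S;\mathbb Z)$ has order at most $\exp(N^{k^{O(1)}})$.*

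*Proof.* Smith normal forms are computable in polynomial time [KB], and ranks in polylogarithmic space [Mu, Bo]. Hardness is [BC]. The order of the torsion of $H_i$ divides a nonzero minor of a boundary matrix, so Hadamard's inequality gives (3). ∎

These results apply in particular to arbitrary complex affine varieties defined over $\mathbb Q$. The torsion bound that follows from cylindrical decomposition is triply exponential.

Theorem 1 is a statement about bit complexity, and its dependence on $\tau$ is $\tau^{k^{O(1)}}$. We do not obtain a coefficient-independent count of arithmetic operations over an arbitrary real closed field. The complex is homotopy equivalent to $S$ but need not be homeomorphic to it.

**The method.** The set $S$ may have doubly exponentially small features. We magnify them by re-embedding a cube, in $k$ rounds. Round $j$ gives bounded geometry to the slices parallel to $\mathbb R^j$. It does so by adjoining, as new coordinates, the logarithm of a local length scale and weighted Taylor coefficients of the slices.

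The difficulty is to bound the number of Taylor coefficients needed. A bound in terms of degrees would at least square the degree in each round. We use instead a finite determinacy property, whose order grows by a factor of only $k^{O(1)}$ per round. After $k$ rounds, singly exponentially many small balls form a good cover.

The construction draws on Nash blow-ups and on Newton–Hensel approximation of arcs. Its charts are in the spirit of Yomdin–Gromov parametrization and complex cells [YC, BN].

## 2. Conventions and standard tools

The symbol $\mathcal E$ denotes a bound of the form $N^{k^{O(1)}}$. Its exponent may increase from one occurrence to the next, but it does so only a bounded number of times. In the one induction of the paper we track the parameters explicitly.

A computation is *efficient* if it has output size at most $\mathcal E$ and can be done in time $\mathcal E$ and also, possibly by another implementation, in work space $(k\log N)^{O(1)}$. We may compose $k^{O(1)}$ rounds of $\mathcal E$ independent efficient computations, provided that all their data obey a common bound $\mathcal E$. Iterated sums and products of $\mathcal E$ rational matrices, of order and bit size at most $\mathcal E$, are efficient. So are iterated sums and products of $\mathcal E$ polynomials in $k^{O(1)}$ variables, of degree and bit size at most $\mathcal E$.

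A first-order formula over $\mathbb Q$ is *admissible* if it has $k^{O(1)}$ variables, $O(1)$ quantifier blocks, and at most $\mathcal E$ atoms, of degree and bit size at most $\mathcal E$. A set or function defined by such a formula is also called admissible.

**(T1) Quantifier elimination** ([Re], with [Bo] to convert parallel time to space). One can efficiently convert an admissible formula to an admissible quantifier-free one, decide an admissible sentence, and list the realizable sign conditions of the polynomials in an admissible formula.

**(T2) Consequences.** An admissible subset of $\mathbb R$ consists of at most $\mathcal E$ points and intervals, whose finite endpoints have modulus at most $2^{\mathcal E}$. An admissible set with empty interior lies in the zero set of an efficiently computable nonzero polynomial: multiply the nonzero polynomials in a quantifier-free description.

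A finite admissible set has at most $\mathcal E$ points, and they can be efficiently approximated within $2^{-\mathcal E}$. To do this, project to each axis, approximate the univariate roots [Ne], and test the resulting boxes by (T1).

**(T3) Implicit functions.** Let $L\geq2$, and let $F(p,h)$ be holomorphic on the ball of radius $1/L$ in a complex normed space. Suppose that $F(0,0)=0$, $\|F\|\le L$ and $\|D_hF(0,0)^{-1}\|\le L$. Then the implicit function $h(p)$ is holomorphic, with $\|h\|\le1/L$, on a ball of radius $L^{-O(1)}$. Indeed, by Cauchy's estimates $h\mapsto h-D_hF(0,0)^{-1}F(p,h)$ is a contraction at that scale.

The same argument applies to a real $C^2$ map. If its first two derivatives on the ball, and its inverse derivative at the centre, are bounded by $L$, then it has an inverse on radius $L^{-O(1)}$ with two derivatives bounded by $L^{O(1)}$.

**Notation.** We write $|\cdot|$ for Hermitian and operator norms, $E\xi$ for $E\circ\xi$, and $\phi_\alpha$ for the Taylor coefficients of a germ $\phi$ at $0$. Real analytic maps are tacitly extended to a complex neighbourhood. A germ is *bounded by $B$ on radius $\rho$* if it extends holomorphically, with that bound, to the polydisc of radius $\rho$. We identify $\mathbb R^j$ with $\mathbb R^j\times0\subset\mathbb R^k$.

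## 3. Flattening one more direction

Let $U=(-4,4)^k$. An *embedding* is a real analytic map $E:U\to\mathbb R^M$ whose first $k$ coordinates are $cx$, for a constant $c\ge1$.

**Definition.** The embedding $E$ is **$(r,K)$-determined** if the following holds for every $x\in U$ and every holomorphic germ $\xi:(\mathbb C,0)\to(\mathbb C^k,x)$. If
$$|\xi_m|\le1\quad(m\ge1),\qquad |(E\xi)_m|\le1\quad(1\le m\le r),$$
then $|(E\xi)_m|\le K^m$ for all $m\ge1$.

**Definition.** The embedding $E$ is **$j$-flat** if there is a linear map $\ell:\mathbb R^M\to\mathbb R^{j\times M}$, of norm at most $1$ for the Frobenius norm on the target, such that $P=\ell\circ E$ has the following property. For every $x\in U$ we have $|P(x)|\le2$, and there is an analytic germ $\zeta:(\mathbb R^j,0)\to(x+\mathbb R^j,x)$ with
$$P(x)\big(E\zeta(u)-E(x)\big)=u,\qquad |(E\zeta)_\alpha|\le1\quad(\alpha\ne0).$$

Every embedding is $0$-flat.

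In this section $E$ is $(r,K)$-determined and $j$-flat, with integers $r,K\ge2$ and $j<k$. A quantity is *moderate* if it is at most $(rKM)^{O(k)}$, with an absolute implied constant. The letter $L$ denotes moderate bounds.

A holomorphic germ $f$ at a point $a$ is *controlled* if $f-f(a)$ is bounded by $L$ on radius $1/L$ about $a$. By the Schwarz lemma, a composition of two controlled germs is controlled.

**Proposition 3.** *There is an $(r',K')$-determined, $(j+1)$-flat embedding*
$$E'=(\mu E,\ \mu\log\sigma,\ E^+):U\to\mathbb R^{M'},$$
*where $\mu$ is a moderate positive integer, $0<\sigma\le1$, $\sup_U|E^+|$ is moderate, and*
$$K'=8(k+1)K,\qquad M'\le r^{O(k)}M,\qquad r\le r'=O\big(r\log(kK)+k\log(rKM)\big).$$

Put $\rho=1/(2(k+1)K)$. We first extend determinacy to several variables.

**Lemma 4.** *Let $\Xi:(\mathbb C^p,0)\to(\mathbb C^k,x)$ be a germ, with $p\le k+1$ and $x\in U$. Suppose that $|\Xi_\alpha|\le1$ for all $\alpha\ne0$ and $|(E\Xi)_\alpha|\le1$ for $1\le|\alpha|\le r$. Then $E\Xi-E(x)$ is bounded by $1$ on radius $\rho$.*

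*Proof.* There are at most $p^m$ monomials of degree $m$. So determinacy applies to $z\mapsto\Xi(za)$ whenever all $|a_i|\le1/p$. The homogeneous part of degree $m$ of $E\Xi$ is therefore bounded by $K^m$ on radius $1/p$, and by $2^{-m}$ on radius $\rho$. Sum over $m\geq1$. ∎

We now prove Proposition 3.

### Step 1. Normal charts and the scale $\sigma$

Put $n=j+1$ and $v=(u,t)\in\mathbb C^j\times\mathbb C$. Let $K_1=(kK)^{c_1}$, for an absolute integer $c_1$ fixed below. Define
$$\Lambda=K_1^2,\qquad w_m=\Lambda^{-\max(0,m-r)},\qquad 
\langle\phi,\phi'\rangle=\sum_{|\alpha|\le2r,\ \alpha_n\ge1}w_{|\alpha|}^2\,\phi_\alpha\cdot\phi'_\alpha .$$
The dot product is complex bilinear.

By flatness, $P(x)DE(x)$ is invertible on $\mathbb R^j$. So for each $\sigma>0$ there is a unique germ $\zeta_x:(\mathbb R^n,0)\to(x+\mathbb R^n,x)$ such that, with $\phi_x=E\zeta_x-E(x)$,
$$P(x)\phi_x(u,t)=u,\qquad\text{the $n$-th coordinate of $\zeta_x(u,t)$ is }x_n+\sigma t. \tag{1}$$

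We have $\phi_{x,\alpha}=a_\alpha(x)\sigma^{\alpha_n}$ with $a_\alpha$ analytic, and the coefficient of $t$ has norm at least $\sigma$. Hence there is a unique $\sigma=\sigma(x)\in(0,1]$ with
$$\langle\phi_x,\phi_x\rangle=1. \tag{2}$$
It is analytic in $x$ by the implicit function theorem. From now on we use this value. We claim that
$$w_{|\alpha|}\,|\phi_{x,\alpha}|\le1\qquad\text{for all }\alpha. \tag{3}$$

For $|\alpha|\le2r$, this follows from (2) if $\alpha_n\ge1$, and from flatness if $\alpha_n=0$. In particular the coefficients of orders $1,\dots,r$ of $\phi_x$ have norm at most $1$. The same then holds for $\zeta_x$, since $c\geq1$.

Let $\tilde\zeta$ be the Taylor polynomial of degree $r$ of $\zeta_x$. By Lemma 4, $\tilde\phi=E\tilde\zeta-E(x)$ is bounded by $1$ on radius $\rho$. The map $g(v)=(P(x)\tilde\phi(v),t)$ is tangent to the identity and bounded by $3$ there. By (T3) we can fix $c_1$ so that $g^{-1}$ maps the polydisc of radius $1/K_1$ into that of radius $\rho$.

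Uniqueness in (1) gives $\zeta_x=\tilde\zeta g^{-1}$. Thus $\phi_x=\tilde\phi g^{-1}$ is bounded by $1$ on radius $1/K_1$. For $|\alpha|=m\ge2r$ we get $w_m|\phi_{x,\alpha}|\le K_1^{2r-m}\le1$. This proves (3).

### Step 2. Normalizing a jet

Work modulo $(v)^{2r+2}$, representing jets by polynomials of degree at most $2r+1$. Use the coordinates $w_{|\alpha|}\psi_\alpha$ and the norm
$$\|\psi\|=\sum_\alpha w_{|\alpha|}|\psi_\alpha|.$$
This norm is within a moderate factor of the Hermitian norm of the coordinates. It is submultiplicative because $w_{a+b}\le w_aw_b$. Each partial derivative has operator norm at most $(2r+1)\Lambda$. So for jets $h=(h_1,\dots,h_j)$ without constant term, Taylor's formula gives
$$\|\psi(u+h,t)\|\le\|\psi\|\exp\Big((2r+1)\Lambda\sum_i\|h_i\|\Big). \tag{4}$$

Let $J(x)$ be the jet of $\phi_x$. Its norm is moderate by (3). Let $\tilde P$ be a matrix near $P(x)$, and $\psi$ a jet without constant term near $J(x)$. We normalize $\psi$ in two stages.

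1. Solve $\tilde P\psi(u+h,t)=u$ for $h$ near $0$, and put $\psi'=\psi(u+h,t)$. At the base point, the derivative in $h$ is the identity, by (1).
2. Solve $\langle\psi'',\psi''\rangle=1$ for $y\in\mathbb C$ near $0$, where $\psi''=\psi'(u,e^yt)$. At the base point, the derivative in $y$ is $2\langle J,t\partial_tJ\rangle\ge2$.

By (4) and (T3), the map
$$\mathcal N_x(\tilde P,\psi)=(y,\psi'')$$
is a controlled germ at $(P(x),J(x))$.

This map recovers $\sigma$ and $J$ from other parametrizations of nearby slices. Let $\Xi(z,v)$ be a holomorphic germ and put $\xi(z)=\Xi(z,0)$. Suppose that:

* $\Xi(0,\cdot)$ has the same jet as $\zeta_x$;
* $\Xi(z,\cdot)$ takes values in $\xi(z)+\mathbb C^n$;
* the $n$-th coordinate of $\Xi(z,v)-\xi(z)$ is $\sigma(x)e^{\kappa(z)}t$, where $\kappa(0)=0$.

Let $\psi(z)$ be the jet of $E\Xi(z,\cdot)-E\xi(z)$. Then, near $z=0$,
$$\mathcal N_x\big(P\xi(z),\psi(z)\big)=\Big(\log\frac{\sigma(\xi(z))}{\sigma(x)}-\kappa(z),\ J(\xi(z))\Big). \tag{5}$$
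Indeed, $\zeta_{\xi(z)}$ is obtained from $\Xi(z,\cdot)$ by a substitution $u\mapsto u+h$ followed by $t\mapsto e^yt$. The jet of $h$ and the number $y$ tend to $0$ with $z$. By (1) and (2), which persist at nearby complex points, they solve the two equations above. Local uniqueness of implicit functions gives (5).

### Step 3. The new coordinates vary slowly in normal charts

Put $F=(E,\log\sigma,J)$. We claim that $F\zeta_x$ is controlled.

Apply (5) to $\Xi(z,v)=\zeta_x(z+v)$, where $z\in\mathbb C^n$ and $\kappa=0$. Here $\psi(z)$ is the jet of $\phi_x(z+\cdot)-\phi_x(z)$. By (3) and the inequality $w_a\le\Lambda^bw_{a+b}$,
$$w_{|\alpha|}|\psi(z)_\alpha|\le\sum_\beta\binom{\alpha+\beta}{\beta}\Lambda^{|\beta|}|z^\beta|=\prod_{i=1}^n(1-\Lambda|z_i|)^{-\alpha_i-1}.$$
This is $O(1)$ on radius $1/(2\Lambda(2r+1+n))$, so $\psi$ is controlled. So are $E\zeta_x$ and $P\zeta_x=P(x)+\ell\phi_x$. The claim follows from (5).

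### Step 4. The new coordinates detect every direction

Let $G$ be $F$ with the jet coordinates of order $2r+1$ deleted. Put $T(x)=D(G\zeta_x)(0)$. For $b=(b',b_n)\in\mathbb R^j\times\mathbb R$, write $T(x)b=(\dot E,\dot y,\dot J)$, and abbreviate $J=J(x)$.

Differentiate the normalization of Step 3 in the direction $b$. We have $\dot E=\partial_bJ(0)$ and $\dot\psi=\partial_b\phi_x-\dot E$, so $P(x)\dot\psi=0$ by (1). The first normalizing equation then gives $\dot h=-(\ell\dot E)J$. Therefore, modulo $(v)^{2r+1}$,
$$\dot J=\partial_bJ-\dot E-(\partial_uJ)(\ell\dot E)J+\dot y\,t\partial_tJ,\qquad\langle J,\dot J\rangle=0. \tag{6}$$

The second equation determines $\dot y$, with denominator $\langle J,t\partial_tJ\rangle\ge1$. Thus $T(x)$ is a fixed rational function of $J(x)$, controlled at each $J(x)$.

The first equation gives $\|\partial_bJ\|\le L|Tb|$. Also $b'=P(x)\dot E$, so $|b'|\le2|Tb|$. Hence $|b_n|\,\|\partial_tJ\|\le L|Tb|$. By (2), $\|\partial_tJ\|\ge1$. We conclude that
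$$|b|\le L\,|T(x)b|. \tag{7}$$

Write $T=QR$ by Gram–Schmidt, so $Q$ has orthonormal columns and $R$ is upper triangular with positive diagonal. Both $|R|$ and $|R^{-1}|$ are moderate.

The map $T\mapsto Q$ is controlled at $T(x)$. To see this, multiply on the right by $R(x)^{-1}$, which does not change $Q$. Then apply (T3) to the Cholesky factorization of a matrix near the identity. Consequently
$$Q(x)=\mathcal Q(J(x)) \tag{8}$$
for a fixed function $\mathcal Q$ that is controlled at each $J(x)$.

Define
$$E'=(\mu G,\ \lambda J,\ \lambda Q).$$
The moderate integer $\lambda\ge3$ is specified in Step 6 and depends only on the bounds for $\mathcal N_x$ and $\mathcal Q$. We then choose $\mu\geq\lambda$, and finally $r'$. The assertions about $M'$ and $E^+$ follow from (3) and $|Q|=1$.

### Step 5. $E'$ is $(j+1)$-flat

Put $P'=(2Q^{\mathsf T},0,0)$. Then $|P'|=2$, and $P'=\ell'\circ E'$ with $|\ell'|=2/\lambda\le1$.

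The germ $g=Q(x)^{\mathsf T}(G\zeta_x-G(x))$ is controlled and has derivative $R(x)$. So $g^{-1}$ is controlled. Set
$$\zeta'(v)=\zeta_x\,g^{-1}\big(v/(2\mu)\big).$$
Then $P'(x)(E'\zeta'(v)-E'(x))=v$.

By Step 3 and (8), the nonconstant coefficients of $G\zeta_xg^{-1}$ and $(J,Q)\zeta_xg^{-1}$ are bounded by $L^{|\alpha|}$. Here $L$ is a moderate integer independent of $\lambda$ and $\mu$. The linear part of $G\zeta_xg^{-1}$ is $TR^{-1}=Q(x)$. Hence
$$|(E'\zeta')_\alpha|\le\frac12+\frac{\lambda L}{2\mu}\quad(|\alpha|=1),\qquad
|(E'\zeta')_\alpha|\le2\mu\Big(\frac L{2\mu}\Big)^{|\alpha|}\quad(|\alpha|\ge2).$$
With $\mu=\lambda L^2$, both bounds are at most $1$.

### Step 6. $E'$ is $(r',K')$-determined

Let $r'\ge r$, and let $\xi$ be an arc at $x$ that satisfies the hypotheses of determinacy for $E'$ and $r'$. The coefficients of $F\xi$ of orders $1,\dots,r'$ then have norm at most $1/\lambda$. Define
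$$\Xi(z,v)=\xi(z)+\big[\zeta_{\xi(z)}(v)-\xi(z)\big],$$
where the bracket keeps only the terms of degree at most $r'$ in $z$ and at most $2r+1$ in $v$. Then
$$E\Xi(z,v)\equiv E\xi(z)+J(\xi(z))(v)\quad\bmod\ (z^{r'+1})+(v)^{2r+2}. \tag{9}$$

For each nonconstant monomial $z^mv^\alpha$ outside this ideal, the coefficient on the right has norm at most $1/w_{|\alpha|}\le\Lambda^{|\alpha|}$. For $m=0$ this is (3), and for $m\geq1$ it is the hypothesis on $F\xi$. All nonconstant coefficients of $\Xi$ obey the same bound: use the hypothesis on $\xi$ if $\alpha=0$, and the first $k$ coordinates of (9) otherwise.

Lemma 4 therefore applies to $\Xi(z,v/\Lambda)$. It shows that $E\Xi-E(x)$ extends, bounded by $1$, to $|z|<\rho$, $|v_i|<\rho/\Lambda$. Note that the factor $\Lambda$ costs nothing in the variable $z$.

Let $\psi(z)$ be the jet of $E\Xi(z,\cdot)-E\xi(z)$. By Cauchy's estimates it extends to $|z|<\rho$, with
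$$\|\psi(z)\|\le A:=(2r+2)^k(\Lambda/\rho)^{2r+1}.$$
This bound is large, but by (9) the germ $\psi$ agrees with $J\xi$ through order $r'$. Splitting the Taylor series at that order gives, for $|z|\le\rho/2$,
$$\|\psi(z)-J(x)\|\le L/\lambda+2^{-r'}A,\qquad |P\xi(z)-P(x)|\le1/\lambda+2^{-r'}. \tag{10}$$

The germ $\Xi$ satisfies the hypotheses of (5), with $e^{\kappa}$ equal to the Taylor polynomial of degree $r'$ of $\sigma(\xi(z))/\sigma(x)$. The coefficients of $\log\sigma(\xi(z))$ of orders $1,\dots,r'$ are at most $1/\lambda$ in modulus. Majorizing the exponential series gives
$$|e^{\kappa(z)}-1|\le e^{1/\lambda}-1\le\tfrac12\qquad(|z|\le\tfrac12).$$
So $\kappa$ is holomorphic and bounded by $1$ there.

Choose $\lambda$ moderate and large enough, and require $2^{r'}\ge\lambda A$. Then (10) keeps $(P\xi(z),\psi(z))$ in the domain on which $\mathcal N_x$ is controlled. By the Schwarz lemma, it also keeps the resulting jet in the domain on which $\mathcal Q$ is controlled. By (5) and (8), $E'\xi-E'(x)$ is bounded by a moderate $L'$ on radius $\rho/2$.

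Require also $2^{r'}\ge L'$. For $m>r'$ we obtain
$$|(E'\xi)_m|\le L'(2/\rho)^m\le(4/\rho)^m=(K')^m.$$
For $m\le r'$ the bound holds by hypothesis. All requirements are met by some $r'=O(r\log(kK)+k\log(rKM))$. This proves Proposition 3. ∎

## 4. An atlas of singly exponential size

Let $g_a\in\mathbb Z[x_1,\dots,x_k]$ be a family of polynomials whose number, degrees and bit sizes are at most $\mathcal E$. Put
$$E_0=\Big(x,\ \Big(\frac1{1+g_a^2},\frac{g_a}{1+g_a^2}\Big)_a\Big):U\to\mathbb R^{M_0}.$$

**Lemma 5.** *$E_0$ is $(r_0,8)$-determined for some $r_0$ with $M_0\le r_0\le\mathcal E$.*

*Proof.* Let $\xi$ satisfy the hypotheses of determinacy. On $|z|\le1/2$ we have $|\xi-x|\le1$. Hence $|g_a\xi|\le2^H$, where $H\le\mathcal E$ does not depend on $r_0$.

Let $\omega=1/(g_a\xi\pm\sqrt{-1})$, and let $\tilde\omega$ be its Taylor polynomial of degree $r_0$. The coefficients of $\tilde\omega$ have modulus at most $2$, so $|\tilde\omega|\le4$ on this disc. The function $(g_a\xi\pm\sqrt{-1})\tilde\omega-1$ is bounded by $2^{H+4}$ there and vanishes to order $r_0+1$.

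If $r_0\ge H+4$, the Schwarz lemma bounds this function by $1/2$ on $|z|\le1/4$. So $\omega$ extends to that disc with $|\omega|\le8$. Therefore $E_0\xi-E_0(x)$ is bounded by $9M_0$ on radius $1/4$. If also $2^{r_0}\ge9M_0$, Cauchy's estimates give the claim. ∎

Apply Proposition 3 $k$ times, obtaining $E_1,\dots,E_k$. The parameters satisfy
$$K_j\le k^{O(k)},\qquad M_j\le r_j^{O(k^2)},\qquad r_{j+1}\le k^{O(1)}r_j.$$
Thus $r_k\le k^{O(k)}r_0$, and **a single $\mathcal E$ bounds the moderate quantities of all $k$ rounds.** The constants $\lambda,\mu,r'$ can be taken to be fixed explicit functions of $r,K,M,k$, so the algorithm can write them down.

We next bound the algebraic complexity. A *presentation* of $E_j$ is a list $y=(y_1,\dots,y_q)$ of analytic functions on $U$, together with the following data:

* $q$ polynomial equations which, with some conditions $y_a>0$, define the graph of $y$ over $U$;
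* polynomials in $(x,y)$ for all $\partial y_a/\partial x_i$ and for the entries of $P$;
* for each coordinate of $E_j$, either a polynomial in $(x,y)$, or an expression $c'\log y_a$ with $c'$ a positive integer and $1/y_a$ in the list.

The presentation has *size at most $D$* if all its polynomials have degree at most $D$, a common denominator at most $2^D$, and integer numerators of $\ell^1$-norm at most $2^D$. We count the constants $c'$ and the entries of $\ell$ among these polynomials. Note that all derivatives of $E_j$ are polynomials in $(x,y)$.

**Proposition 6.** *One can efficiently compute a presentation of the $k$-flat embedding $E=E_k$, with $q=O(k^2)$ and size at most $\mathcal E$. On $[-3,3]^k$ we have $|E|\le\mathcal E$, and the first three derivatives of $E$ are bounded by $2^{\mathcal E}$.*

*Proof.* For $E_0$, use the single function $1/\prod_a(1+g_a^2)$. Suppose that $E_j$ has a presentation of size $D$. In the notation of Section 3, adjoin
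$$\omega=\det\Big(P\frac{\partial E_j}{\partial(x_1,\dots,x_j)}\Big)^{-1},\quad \sigma,\quad\sigma^{-1},\quad\langle J,t\partial_tJ\rangle^{-1},\quad\Gamma_1^{-1/2},\dots,\Gamma_n^{-1/2},$$
where the $\Gamma_i$ are the leading principal minors of $T^{\mathsf T}T$. These are at most $k+4$ new functions.

To compute the coefficients $a_\alpha(x)$ of Step 1, fix $x$ and use $x'\mapsto(P(x)E_j(x'),x'_n)$ as coordinates on the slice through $x$. Let $\omega'$ be the reciprocal of their Jacobian determinant at $x'$. By Cramer's rule, the coordinate vector fields act as derivations on polynomials in $x,y(x),x',y(x'),\omega'$, with coefficients of size at most $LD$.

We obtain $\alpha!\,a_\alpha(x)$ by applying $|\alpha|\le2r+1$ of these derivations to $E_j(x')$ and then setting $x'=x$. Each application *adds* at most $LD$ to the size. So the $a_\alpha$ are polynomials in $(x,y,\omega)$ of size at most $LD$, for a larger moderate $L$.

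Equation (2) now defines $\sigma$, and $J_\alpha=a_\alpha\sigma^{\alpha_n}$. Equation (6) gives $T$. The $i$-th column of $Q$ is the usual Gram–Schmidt determinant times $(\Gamma_{i-1}\Gamma_i)^{-1/2}$, where $\Gamma_0=1$. The derivatives of the new functions are given by
$$\partial(f^{-1})=-f^{-2}\partial f,\qquad \partial(f^{-1/2})=-\tfrac12f^{-3/2}\partial f,$$
$$\partial\sigma=-\sigma\,\langle J,t\partial_tJ\rangle^{-1}\sum_{|\alpha|\le2r,\ \alpha_n\ge1}w_{|\alpha|}^2\,\sigma^{2\alpha_n}\,a_\alpha\cdot\partial a_\alpha .$$
This is a bounded number of stages, each multiplying the size by a moderate factor. So $D'\le LD$, with $L$ independent of $D$. After $k$ rounds the size is at most $\mathcal E$.

Repeated application of derivations is an iterated matrix product on a space of polynomials of dimension at most $\mathcal E$. The computation is therefore efficient.

By (T2), the maximum of $|y|$ on $[-3,3]^k$ is at most $2^{\mathcal E}$. This bounds the derivatives of $E$. It also gives $|\log\sigma|\le\mathcal E$ for each of the $k$ scales. Every other coordinate is bounded by $\mathcal E$ when it is introduced, and the product of the $k$ factors $\mu$ is at most $\mathcal E$. Hence $|E|\le\mathcal E$. ∎

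From now on $E=E_k:U\to\mathbb R^M$, and $U$ carries the Riemannian metric induced by $E$. Let $\mathbb B(t)\subset\mathbb R^k$ be the open Euclidean ball of radius $t$.

A **$C$-chart** is a $C^2$ diffeomorphism $\varphi$ from $\mathbb B(1/C)$ onto an open subset of $U$ such that, everywhere,
$$|D(E\varphi)|\le C,\qquad|D^2(E\varphi)|\le C,\qquad|D(E\varphi)b|\ge|b|/C.$$
For $C\ge1$, such charts have two properties.

**(C1)** For $t\le1/C$, the set $\varphi(\mathbb B(t))$ lies between the open metric balls of radii $t/C$ and $Ct$ about $\varphi(0)$. Indeed, $\varphi$ is $C$-Lipschitz, and a path from $\varphi(0)$ that leaves this set has length at least $t/C$.

**(C2)** A transition map $\theta=\varphi^{-1}\psi$ between $C$-charts satisfies $C^{-2}|b|\le|D\theta\,b|\le C^2|b|$ and $|D^2\theta|\le2C^6$. This follows by differentiating $E\psi=(E\varphi)\theta$ twice.

Let $\zeta_x$ now denote the germ given by $k$-flatness. For $x\in[-2,2]^k$, both $\zeta_x-x$ and $E\zeta_x-E(x)$ are bounded by $1$ on radius $1/(2k)$. The identity $P(x)(E\zeta_x(u)-E(x))=u$ persists at the real points of this polydisc. So $\zeta_x$ is injective there, and $|D(E\zeta_x)b|\ge|b|/2$. By Cauchy's estimates, $\zeta_x$ restricts to a $k^{O(1)}$-chart.

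**Proposition 7.** *There is $C_0=k^{O(1)}$ with the following property. Given $\epsilon\ge1/\mathcal E$, one can efficiently compute $C_0$-charts $\varphi_1,\dots,\varphi_V$, $V\le\mathcal E$, such that every point of $[-1,1]^k$ is within distance $\epsilon$ of some $\varphi_i(0)$. The charts are polynomial maps over $\mathbb Q$, of degree and bit size at most $\mathcal E$.*

*Proof.* Let $h=1/\mathcal E$ be a small rational number. To a polynomial coordinate of $E$, assign the grid $h\mathbb Z$. To a coordinate $c'\log y_a$, assign the grid on which $y_a$ is an integer power of $1+h/c'$. Each grid has spacing between $h/2$ and $h$, so it has at most $\mathcal E$ points in the range of $E$ on $[-2,2]^k$.

Let $Z$ be the set of $p\in[-2,2]^k$ for which there is a $k$-element set $I$ of coordinates such that $E_I(p)$ is a grid point and $\det DE_I(p)\ne0$. This set is admissible. It is finite because nondegenerate solutions are isolated. So $|Z|\le\mathcal E$.

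Let $x\in[-1,1]^k$. By Cauchy–Binet, some $I$ satisfies $|\det D(E_I\zeta_x)(0)|\ge2^{-k}M^{-k/2}$. By (T3), $E_I\zeta_x$ has an $\mathcal E$-Lipschitz inverse on a ball of radius $1/\mathcal E$. These bounds do not depend on $h$. So for $h$ small enough, some point of $Z$ is within distance $\epsilon/2$ of $x$.

For $p\in Z$, let $\varphi_p$ be the Taylor polynomial of degree $H$ of $\zeta_p$, with its coefficients approximated by rationals within $2^{-H}$. On $\mathbb B(1/(4k))$, its $C^2$-distance from $\zeta_p$ is at most $(kH)^{O(1)}2^{-H}$.

The first three derivatives of $E$ are at most $2^{\mathcal E}$. So some $H\le\mathcal E$ makes $E\varphi_p$ differ from $E\zeta_p$ by at most $1/8$ in $C^2$, and puts $\varphi_p(0)$ within distance $\epsilon/2$ of $p$. The derivative of $P(p)E\varphi_p$ is then within $1/4$ of the identity, so $\varphi_p$ is injective. Thus $\varphi_p$ restricts to a $C_0$-chart.

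Finally, the derivations in the proof of Proposition 6, now for the coordinates $x'\mapsto P(p)E(x')$, express the required coefficients of $\zeta_p$ as polynomials of size at most $\mathcal E$ in
$$\big(p,\ y(p),\ \det(P(p)DE(p))^{-1}\big).$$
These tuples form a finite admissible set, so (T2) supplies the approximations. ∎

## 5. Replacing $S$ by a domain with controlled boundary

We use the following device twice.

**Lemma 8.** *Let $V\le\mathcal E$. For each nonempty $I\subset\{1,\dots,V\}$ with $|I|\le k+1$, let $H_I$ be a nonzero integer polynomial in variables indexed by $I$, of degree and bit size at most $\mathcal E$. One can efficiently find rationals $\nu_i\in[1,2]$, with a common denominator at most $\mathcal E$, such that all $H_I((\nu_i)_{i\in I})$ are nonzero.*

*Proof.* Put $D=1+\sum_I\deg H_I$ and $W=(k+1)DV^k$. Set $\nu_i=1+W^{-1}\sum_{l=0}^kz_l\,i^l$. By Vandermonde, each map $z\mapsto(\nu_i)_{i\in I}$ is surjective. So $\prod_IH_I$ is a nonzero polynomial in $z$ of degree less than $D$. Search $z\in\{0,\dots,D\}^{k+1}$. ∎

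**Lemma 9.** *One can efficiently compute integer polynomials $g_a$ and a family $\mathcal S$ of index sets such that:*

1. *$Y=\bigcup_{A\in\mathcal S}\bigcap_{a\in A}\{g_a\ge0\}$ is homotopy equivalent to $S$;*
2. *$\bigcap_{a\in A}\{g_a\ge-1\}\subset(-1,1)^k$ for each $A\in\mathcal S$;*
3. *at every $x$, the gradients of the $g_a$ with $|g_a(x)|\le1$ are linearly independent.*

*Proof.* Substitute $x_i/(1-x_i^2)$ for $x_i$, clear denominators, and add the conditions $1-x_i^2>0$. This replaces $S$ by a homeomorphic subset of $(-1,1)^k$. Call the resulting polynomials $f_i$, and use (T1) to list the sign conditions that make up $S$.

For $|I|\le k+1$, the critical values of $(f_i)_{i\in I}$ form an admissible set with empty interior, by Sard's theorem. When $|I|=k+1$, this set is the whole image. By (T2) it lies in a hypersurface $\{H_I=0\}$. Multiplying over all sign changes of the variables, we may assume that $H_I$ is invariant under them. Choose $\nu_i$ by Lemma 8.

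Define $S_{\delta,\varepsilon}$ by making the following replacements in each sign condition of $S$:
$$f_i>0\ \leadsto\ f_i\ge\nu_i\delta,\qquad f_i<0\ \leadsto\ f_i\le-\nu_i\delta,\qquad f_i=0\ \leadsto\ |f_i|\le\nu_i\varepsilon.$$
For $e=(e_1,\dots,e_{2k+2})=(\varepsilon_0,\delta_0,\dots,\varepsilon_k,\delta_k)$, put $Y(e)=\bigcup_{l=0}^kS_{\delta_l,\varepsilon_l}$. Gabrielov and Vorobjov [GV, Lemma 1.9 and Theorem 1.10] prove that
$$Y(e)\simeq S\qquad\text{for }0<e_1\ll\dots\ll e_{2k+2}\ll1.$$
Here each parameter is sufficiently small in terms of the later ones, and we apply their theorem to the functions $f_i/\nu_i$.

To make this effective, consider the polynomials $H_I((\nu_ie_{l(i)})_{i\in I})$ in $e$, for all $I$ and all assignments $i\mapsto l(i)$. They are nonzero, as one sees at $e=(1,\dots,1)$. After clearing denominators, they have degree at most $D$ and $\ell^1$-norm at most $2^D$, for some $1\le D\le\mathcal E$. None of them vanishes on
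$$\Omega=\{e:\ 0<e_l<2^{-D}e_{l+1}^D\text{ for all }l\},\qquad e_{2k+3}:=1.$$
Indeed, on $\Omega$ the monomial with lexicographically least exponent is more than $2^D$ times every other monomial that occurs.

Hence, for $e\in\Omega$, the hypersurfaces $f_i=\pm\nu_ie_l$ are smooth and meet transversally. The family $Y(e)$ is proper over $\Omega$, and its natural strata map submersively to $\Omega$. The set $\Omega$ is connected, since it is convex in logarithmic coordinates. By Thom's first isotopy lemma, all these $Y(e)$ are homeomorphic. As $\Omega$ meets the range of parameters covered by [GV], they are all homotopy equivalent to $S$.

Fix a rational $e\in\Omega$ of bit size $(2D)^{O(k)}\le\mathcal E$. Let the $g_a$ be the polynomials
$$W(\pm f_i-\nu_i\delta_l),\qquad W(\pm f_i+\nu_i\varepsilon_l),$$
where the positive integer $W$ clears denominators. This gives (1), and (2) holds once $W\delta_0>1$.

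Distinct thresholds for the same $f_i$ differ by at least $2^{-\mathcal E}$. At each tuple of thresholds, $|H_I|\ge2^{-\mathcal E}$, and the gradient of $H_I$ is at most $2^{\mathcal E}$ nearby. Take $W\le2^{\mathcal E}$ large enough. Then the $g_a$ with $|g_a(x)|\le1$ come from distinct $f_i$, and any $k+1$ or fewer of these $f_i$ take a regular value at $x$. This gives (3). ∎

Apply Section 4 to these $g_a$. Let $\chi$ be the $C^2$ function that equals $0$ for $t\le-1$, equals $1$ for $t\ge0$, and equals $30\int_{-1}^tu^2(1+u)^2du$ in between. Put
$$\Phi=\prod_{A\in\mathcal S}\Big(1-\prod_{a\in A}\chi(g_a)\Big).$$
Then $\Phi^{-1}(0)=Y$ and $\{\Phi<1\}\subset(-1,1)^k$. The function $\Phi$ and its derivative are admissible, as one sees by listing the sign conditions of the $g_a$ and $g_a+1$.

The function $\Phi$ has no critical value in $(0,1)$. Suppose $0<\Phi(x)<1$, and choose a vector along which all $g_a$ with $|g_a(x)|\le1$ have positive derivative. Along it, each factor of $\Phi$ has nonpositive derivative and at least one has negative derivative. All factors are positive, so $D\Phi(x)\neq0$.

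The compact sets $\{\Phi\le\gamma\}$, $0<\gamma<1$, are therefore all homotopy equivalent. For small $\gamma$ they deformation retract onto $Y$, by triangulation of the semi-algebraic function $\Phi$ on $[-1,1]^k$. So
$$\{\Phi\le\gamma\}\simeq S\qquad(0<\gamma<1).$$

**Lemma 10.** *One can efficiently find a rational $\gamma\in[1/3,2/3]$ and an integer $C\le\mathcal E$ with the following property. Put $X=\{\Phi\le\gamma\}$. For each $x\in X$ there is a $C$-chart $\psi$ with $\psi(0)=x$ and $\psi^{-1}(X)$ convex.*

*Proof.* We use a quantitative Sard argument (compare [YC]). Gradients are taken in the metric induced by $E$. For $\delta>0$, call $\gamma\in[1/3,2/3]$ *bad* if the compact set $\{\Phi=\gamma,\ |\nabla\Phi|\le\delta\}$ is nonempty. In that case let $x(\gamma)$ be its lexicographically least point.

These definitions are admissible with $\delta$ as a free variable. Each coordinate of $E$ is an admissible function or a multiple of the logarithm of one. So the bad set splits into at most $\mathcal E$ points and intervals, such that every coordinate of $E(x(\gamma))$ is $C^1$ and monotone on each interval.

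Since $M\le\mathcal E$ and $|E|\le\mathcal E$, there is $\mathcal E_1\le\mathcal E$, independent of $\delta$, that bounds both the number of pieces and the total length of the curve $E(x(\gamma))$. On each interval,
$$1=\frac d{d\gamma}\Phi(x(\gamma))\le\delta\,\Big|\frac d{d\gamma}E(x(\gamma))\Big|.$$
Thus the bad set has measure at most $\delta\mathcal E_1$. For $\delta=1/(6\mathcal E_1)$, its complement in $[1/3,2/3]$ contains an interval of length $1/\mathcal E$. We find a value $\gamma$ that is not bad by testing a grid with (T1).

Where $|g_a|\le1$, the function $g_a$ is the quotient of $g_a/(1+g_a^2)$ by $1/(1+g_a^2)\ge1/2$. Both are coordinates of $E$ divided by $c\ge1$. Elsewhere $\chi(g_a)$ is locally constant. So, for $x\in X$, the first two derivatives of $f=\Phi\zeta_x$ on $\mathbb B(1/(4k))$ are bounded by some $B$ with $k\le B\le\mathcal E$.

If $f\neq\gamma$ throughout $\mathbb B(\delta/(4B))$, then this ball maps into $X$, and we restrict $\zeta_x$. Otherwise $|Df|\ge\delta/2$ at some point of the ball, so $|Df(0)|\ge\delta/4$. Rotate coordinates so that $Df(0)$ points along the first axis. By (T3), invert the map
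$$u\mapsto(f(u)-f(0),u_2,\dots,u_k).$$
Composing $\zeta_x$ with the inverse gives an $\mathcal E$-chart in which $X$ is the intersection of a ball and a half-space. ∎

## 6. Proof of Theorem 1

### A good cover

Take $X\simeq S$ and $C$ from Lemma 10, enlarging $C$ so that $C\ge\max(4,C_0)$. Put $\eta=C^{-16}$. Compute the charts $\varphi_1,\dots,\varphi_V$ of Proposition 7 with $\epsilon=\eta/(2C)$. On the image of $\varphi_i$, define the admissible function
$$h_i=|\varphi_i^{-1}|^2/\eta^2.$$

For $|I|=k+1$, the image of $(h_i)_{i\in I}$ is admissible and has empty interior. By (T2) and Lemma 8, choose $\nu_i\in[1,2]$ so that no point satisfies $k+1$ of the equations $h_i=\nu_i$. By (C1), the compact sets $B_i=\{h_i\le\nu_i\}$ cover $X$. For a nonempty set $A$ of indices, put
$$X_A=X\cap\bigcap_{i\in A}B_i.$$

Let $x\in X_A$. Let $\psi$ be the chart at $x$ from Lemma 10, and put $t=4C^2\eta$. For $i\in A$, property (C1) shows that $B_i\subset\psi(\mathbb B(t))$. It also shows that $\theta=\varphi_i^{-1}\psi$ is defined on $\mathbb B(t)$, with $|\theta|\le5C^4\eta$. By (C2), for a unit vector $b$,
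$$\tfrac12D^2|\theta|^2(b,b)=|D\theta\,b|^2+\theta\cdot D^2\theta(b,b)\ge C^{-4}-10C^{10}\eta>0.$$
So all $h_i\psi$, $i\in A$, are strictly convex on $\mathbb B(t)$, and $\psi^{-1}(X_A)$ is convex.

Every nonempty $X_A$ is therefore contractible. The compact semi-algebraic sets $X\cap B_i$ are subcomplexes of some triangulation of $X$. By the nerve theorem [Bj], the complex
$$\Sigma=\{A:X_A\ne\emptyset\}$$
is homotopy equivalent to $X$, and hence to $S$.

### Collapsing the nerve

The complex $\Sigma$ may have very large dimension. We collapse it by a minimization argument in the style of [We, BE].

For $A\in\Sigma$, let $i=\min A$, and let $x_A$ be the unique minimizer of $h_i$ on $X_A$. Suppose that some $j>i$ has $h_j(x_A)$ defined and less than $\nu_j$. Take the least such $j$, and pair $A$ with the set obtained by adding or removing $j$.

This partner lies in $\Sigma$ and has the same least element and the same minimizer. That is clear when $j$ is added. When $j$ is removed, $x_A$ remains a local minimizer, and so remains the global one by convexity. The pairing is therefore an involution.

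If $A$ is unpaired, then $h_l(x_A)=\nu_l$ for all $l\in A\setminus\{i\}$. Hence $|A|\le k+1$.

Let $\Delta$ consist of the faces of $\Sigma$ with at most $k+1$ vertices, together with their partners. It is a subcomplex of dimension at most $k+1$. Its complement in $\Sigma$ is a union of pairs $(A,A\cup\{j\})$ with $j\notin A$. Remove these pairs in decreasing lexicographic order of the key
$$\big(-\min A,\ h_{\min A}(x_A),\ |A|\big).$$

Each removal is an elementary collapse. To check this, let $A'\supsetneq A$ be a face of $\Sigma$. It is not in $\Delta$, and the first two entries of its key are lexicographically at least those of $A$. If they are greater, its pair has already been removed. If they are equal, then $x_{A'}=x_A$, so $A'$ is paired using the same $j$. The smaller member $A'\setminus\{j\}$ of its pair contains $A$, so that pair has already been removed unless $A'=A\cup\{j\}$.

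Hence $\Delta\simeq\Sigma\simeq S$.

### The algorithm

1. Compute the polynomials $g_a$ of Lemma 9.
2. Compute the presentation of $E$ by Proposition 6.
3. Find $\gamma$ and $C$ by Lemma 10.
4. Compute the charts $\varphi_i$ and the numbers $\nu_i$.
5. For each $A$ with $1\le|A|\le k+1$ and each $j$, decide the sentences "$X_A\ne\emptyset$" and "$h_j(x_A)<\nu_j$". Output $\Delta$.

Step 5 involves at most $\mathcal E$ sentences, and each is admissible. The full nerve $\Sigma$ is never constructed. Every step is efficient, which proves both the time bound and the space bound. ∎
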